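\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\ff}{\mathbb F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bt}{b^{(2)}}
\newcommand{\actdim}{\operatorname{actdim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lk}{\operatorname{Lk}}
\numberwithin{equation}{section}

\begin{document}
\title{Action dimension and homology growth\\ at odd primes}
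\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The mod $p$ versions of the Action Dimension Conjecture and the Singer Conjecture are known to be false when $p$ is odd. We prove substitutes for them for virtually residually poly-$\zz$ groups, a class which contains the virtually special groups. If the $k^{th}$ mod $p$ $L^2$-Betti number is nonzero, then the action dimension is at least $pk/(p-1)$. So, for a closed aspherical $n$-manifold these numbers vanish unless $n/p\le k\le n-n/p$. We also prove a thickening theorem with the same constant $p/(p-1)$. It shows that the range is asymptotically sharp for $p=3$, and that for $p\ge5$ homology growth reaches asymptotically as far as the degrees $n/4$ and $3n/4$.
\medskip

\noindent
\textbf{AMS classification numbers}. Primary: 20F65, 57S30, 57Q35. Secondary: 20J06, 55S05, 57R67.
\end{abstract}

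\section*{Introduction}

Let $G$ be a countable group. Its \emph{action dimension}, $\actdim G$, is the least $n$ such that $G$ acts properly on a contractible $n$-manifold. If $G$ has a finite classifying space $BG$ of dimension $k$, then $\actdim G\le 2k$. Lower bounds usually come from the mod $2$ van Kampen obstruction, by the method of Bestvina, Kapovich and Kleiner \cite{bkk}. In this way the action dimension was computed for many right-angled Artin groups in \cite{ados}, and for many Artin groups, graph products and arrangement groups by Davis, Le and Schreve in \cite{dls}.

One purpose of those computations was to test the Action Dimension Conjecture of Davis and Okun \cite{do}, according to which $\bt_k(G)\ne0$ forces $\actdim G\ge 2k$. It implies the Singer Conjecture, which says that the $L^2$-Betti numbers of a closed aspherical $n$-manifold vanish in degrees $\ne n/2$. (The relation between the two conjectures is studied in \cite{os}. A proof of the Singer Conjecture for $n=4$ is given in the recent preprint \cite{openai}.)

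Both conjectures have versions over a field $\ff$. Suppose $G$ is residually poly-$\zz$. For example, $G$ could be a finitely generated group which is special, or residually torsion-free nilpotent, or RFRS. Then $\ff G$ has a canonical embedding in a division ring $\cD_G$, and one puts
\[
\bt_k(G;\ff):=\dim_{\cD_G}H_k(G;\cD_G).
\]
These numbers are multiplicative under passage to subgroups of finite index, so they are also defined for virtually residually poly-$\zz$ groups. They measure homology growth. If $G$ is residually poly-$\zz$ and $BG$ is finite, then
\begin{equation}\label{e:growth}\tag{$*$}
\bt_k(G;\ff)\le \inf_{G'}\frac{b_k(G';\ff)}{[G:G']},
\end{equation}
where $G'$ ranges over the subgroups of finite index \cite{jz}. Equality holds when $G$ is residually torsion-free nilpotent \cite[Theorem 3.6]{aos24}.

Avramidi, Okun and Schreve \cite{aos21,aos24} showed that both conjectures fail over $\ff_p$ for every odd prime $p$: there are closed aspherical $7$-manifolds with mod $p$ homology growth in degree $4$. (See \cite{aos26} for recent work on $p=2$.) Products of these manifolds have growth in degree $k=4n/7$. This leaves open whether anything survives of the two conjectures at an odd prime, and how far from the middle dimension homology growth can occur. Our first theorem shows that a definite part survives.

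\begin{thmA}[cf.\ Subsection~\ref{ss:lower}]
Suppose $G$ is virtually residually poly-$\zz$ and $p$ is a prime. If $\bt_k(G;\ff_p)\neq0$, then
\[
\actdim G\ \ge\ \frac{p}{p-1}\,k .
\]
\end{thmA}

For $p=2$ this is the bound $2k$ of the conjecture. Our main concern is with odd $p$. The same constant appears in an upper bound, which needs no residual hypothesis.

\begin{thmB}[cf.\ Section~\ref{s:thick}]
Suppose $BG$ is a finite complex of dimension $k\geq 1$, and that $H^j(G;\zz G)\otimes\zz[1/p]=0$ for all $j>r$. If
\[
n\ \ge\ \max\Big\{\frac{p}{p-1}\,k+2,\ \ 2r+2,\ \ 6\Big\},
\]
then $BG$ is homotopy equivalent to a compact smooth $n$-manifold with boundary. In particular, $\actdim G\le n$.
\end{thmB}

Thus, if $G$ satisfies the hypotheses of both theorems and $2r\le pk/(p-1)$, its action dimension is determined to within $2$. We apply the two theorems to graph products. For each odd prime $p$, let $H_p$ be the commutator subgroup of a graph product of large elementary abelian $2$-groups over a flag triangulation of the Moore space $S^1\cup_pD^2$ (see Example~\ref{ex:seed}). It is a special group of geometric dimension $3$.

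\begin{thmC}[cf.\ Subsection~\ref{ss:gp}]
Let $G=(H_p)^m$, with $m\ge1$. Then $\bt_{3m}(G;\ff_p)\ne0$, and the following hold.
\begin{enumerate}[\upshape (i)]
\item If $p=3$, then $\lceil 9m/2\rceil\le\actdim G\le\lceil 9m/2\rceil+2$.
\item If $p\ge5$, then $4m\le \actdim G\le 4m+2$.
\end{enumerate}
\end{thmC}

For every odd $p$ these groups have cohomological dimension $3m$ over $\zz$ and $2m$ over $\ff_2$. In case (i) the action dimension exceeds twice the mod $2$ dimension by at least $m/2$. The excess is detected by an obstruction at the prime $3$.

For closed manifolds we get the following. We write $\bt_k(M;\ff)$ for $\bt_k(\pi_1M;\ff)$ when $M$ is aspherical.

\begin{thmD}[cf.\ Subsections~\ref{ss:lower} and \ref{ss:closed}]
Let $p$ be a prime.
\begin{enumerate}[\upshape (i)]
\item If $M$ is a closed aspherical $n$-manifold with virtually residually poly-$\zz$ fundamental group, then
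\[
\bt_k(M;\ff_p)=0\quad\text{unless}\quad \frac np\le k\le n-\frac np .
\]
\item Suppose $p$ is odd. For each $m\ge1$ there is a closed aspherical manifold $M$, with residually poly-$\zz$ fundamental group, such that $\bt_{3m}(M;\ff_p)\neq0$ and
\[
\dim M\le\begin{cases}\lceil 9m/2\rceil+2,&\text{if }p=3,\\ 4m+2,&\text{if }p\ge5.\end{cases}
\]
\end{enumerate}
\end{thmD}

Let $\rho_p$ be the supremum of $k/n$ over all $M$ as in (i) with $n>0$ and $\bt_k(M;\ff_p)\ne0$. The mod $p$ Singer Conjecture predicted $\rho_p=1/2$. Theorem D gives
\[
\rho_3=\frac23,\qquad\text{and}\qquad \frac34\le\rho_p\le1-\frac1p\quad\text{for }p\ge5 .
\]
So, mod $3$ homology growth is confined to the middle third of the degrees, and it reaches both ends of that interval asymptotically. We do not determine $\rho_p$ for $p\ge5$.

The proofs use two techniques.
\begin{enumerate}[\upshape (I)]
\item (\emph{Powers}). By Poincar\'e duality, a nonzero class in $H_k(G;\cD_G)$ gives a compactly supported class $x$ of degree $n-k$ on an $n$-manifold model for $BG$. Steenrod's equivariant $p^{th}$ power of $x$ is nonzero. It has degree $p(n-k)$ and coefficients in $\cD_G^{\otimes p}$. We prove that $\cD_G^{\otimes p}$ is a flat module, so that there is no such cohomology in degrees $<n$. Hence, $p(n-k)\ge n$. (The use of cyclic powers in embedding problems goes back to Wu \cite{wu}.)
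\item (\emph{Telescopes}). To thicken $BG$ one must find the boundary of the thickening. As in the work of Klein \cite{klein1,klein2}, this is a problem of equivariantly desuspending the dualizing spectrum of $G$. We solve it with a mapping telescope, using the eigenspace method of Cooke and Smith \cite{cs}, and then apply surgery.
\end{enumerate}
The idea of getting mod $p$ homology growth from graph products of large finite groups over Moore spaces is taken from \cite{aos24}. The gap between the cohomological dimensions of $H_p$ at different primes is of the kind found by Bestvina--Mess \cite{bm} and Dranishnikov \cite{dran}.

The paper is organized as follows. In Section~\ref{s:div} we recall the division rings $\cD_G$ and prove the flatness theorem. In Section~\ref{s:obs} we deduce the lower bounds. In Section~\ref{s:thick} we construct thickenings. In Section~\ref{s:ex} we treat graph products and closed manifolds, and in Section~\ref{s:q} we list some questions.

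\section{Division rings}\label{s:div}

In this section $\ff$ is a field and $G$ is a countable, residually poly-$\zz$ group. Unadorned tensor products are over $\ff$, and groups act on them diagonally.

\subsection{Betti numbers}\label{ss:betti}

By Jaikin-Zapirain \cite[Corollary 1.3]{jz}, $\ff G$ embeds in a \emph{Hughes-free} division ring $\cD_G$, which it generates as a division ring. This embedding is unique \cite{hughes}. For $H\le G$, the division subring generated by $\ff H$ is $\cD_H$. By Gr\"ater \cite[Corollary 8.3]{grater}, elements of distinct cosets of $H$ are linearly independent over $\cD_H$. We regard $\cD_G$ as a left $G$-module, so that $H_*(G;\cD_G)$ is a right $\cD_G$-vector space. We use the following standard consequences.
\begin{enumerate}[\upshape (a)]
\item If $K$ is normal in $H$ and $H/K$ is infinite cyclic, generated by the image of $t$, then $\cD_H$ is the Ore field of fractions of the skew Laurent polynomial ring $\cD_K[t^{\pm1}]$. So, it embeds in each of the Laurent series rings $\cD_K((t))$ and $\cD_K((t^{-1}))$.
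\item For $H\le G$ we have $\dim_{\cD_G}H_k(H;\cD_G)=\bt_k(H;\ff)$. If $H$ has finite index, then $\bt_k(H;\ff)=[G:H]\,\bt_k(G;\ff)$.
\item If $BG$ and $BH$ are finite, then $\bt_k(G\times H;\ff)=\sum_{i+j=k}\bt_i(G;\ff)\,\bt_j(H;\ff)$. (A complex of vector spaces over a division ring is chain equivalent to its homology.)
\item By uniqueness, $g\mapsto g^{-1}$ extends to an anti-automorphism of $\cD_G$. Hence, if $BG$ is finite, $H_k(G;\cD_G)$ and $H^k(G;\cD_G)$ have the same dimension. In particular, $\bt_k(M;\ff)=\bt_{n-k}(M;\ff)$ for a closed, orientable, aspherical $n$-manifold $M$ with $\pi_1M=G$.
\end{enumerate}

\subsection{Laurent coefficients}\label{ss:laurent}

Choose a descending sequence of normal subgroups of $G$ with poly-$\zz$ quotients and trivial intersection. Refine it to a series
\[
G=G_0\rhd G_1\rhd G_2\rhd\cdots
\]
in which $G_j/G_{j+1}$ is infinite cyclic, generated by the image of some $t_j\in G_j$. (The series may end with the trivial group after finitely many steps.) Put $\cD_j=\cD_{G_j}$. By (a), each $a\in\cD_j$ has two expansions $\sum a_mt_j^m$ with $a_m\in\cD_{j+1}$, one in ascending and one in descending powers of $t_j$.

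\begin{definition}
A \emph{successor} of $a\in\cD_j$ is an element $t_j^la_mt_j^{-l}\in\cD_{j+1}$, where $l,m\in\zz$ and $a_m$ is a coefficient in either expansion of $a$.
\end{definition}

Note that the successors of an element of $\ff G_j$ lie in $\ff G_{j+1}$. The next lemma is proved by an induction on complexity in the manner of \cite{hughes,dhs}. Expansions of this kind also underlie Kielak's fibering theorem \cite{kielak}.

\begin{lemma}\label{l:descent}
There is no infinite sequence $a^{(0)},a^{(1)},\dots$ such that $a^{(j)}\in\cD_j-\ff G_j$ and $a^{(j+1)}$ is a successor of $a^{(j)}$ for all $j$.
\end{lemma}

\begin{proof}
We define \emph{expressions} over a subgroup $H$, and their values in $\cD_H$, by recursion. An expression is a finite formal sum of terms. A \emph{term} is a formal product
\[
T=\lambda\, g_0A_1^{-1}g_1\cdots A_l^{-1}g_l ,
\]
where $l\ge0$, $\lambda\in\ff^*$, $g_i\in H$, and the $A_i$ are expressions with nonzero value. Every element of $\cD_H$ is the value of an expression.

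The \emph{support} of $T$ is the finite set $S(T)=g_0S(A_1)^{-1}g_1\cdots S(A_l)^{-1}g_l$, and the support of a sum is the union of the supports of its terms. If $S(A)=\{g\}$, then the value of $A$ lies in $\ff g$. The \emph{exponent} $e$ and the \emph{complexity} $c$ are the ordinals defined by
\[
e(T)=\omega^{c(A_1)}\oplus\cdots\oplus\omega^{c(A_l)},\qquad c(T_1+\cdots+T_s)=\omega^{e(T_1)}\oplus\cdots\oplus\omega^{e(T_s)} .
\]
Here $\oplus$ is the natural sum. It is strictly increasing in each variable, and a finite natural sum of ordinals $<\omega^\alpha$ is $<\omega^\alpha$. A product of terms is a term, and exponents add. Conjugating an expression by a group element conjugates its support and preserves its complexity.

Put $H=G_j$, $K=G_{j+1}$ and $t=t_j$. Call an expression $A$ over $H$ \emph{homogeneous} if $S(A)$ lies in a single coset $Kt^m$. We claim the following, for either expansion of the value of $A$.
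\begin{enumerate}[\upshape (1)]
\item If $A$ is homogeneous, then only the coefficient of $t^m$ can be nonzero. It is the value of an expression over $K$ with complexity $c(A)$ and support $S(A)t^{-m}$.
\item If $A$ is not homogeneous, then every coefficient is the value of an expression over $K$ of complexity $<c(A)$.
\end{enumerate}
Both are proved by induction on the construction of $A$. A term $T$ is homogeneous if and only if all of its $A_i$ are. In that case (1) follows by moving the powers of $t$ to the right.

Suppose some $A_i$ is not homogeneous. Each coefficient of $A_i^{-1}$ is a finite sum of products of $t$-conjugates of coefficients of $A_i$ and of the inverse of the leading coefficient of $A_i$. By induction, the coefficients of $A_i$ have expressions of complexity $<c(A_i)$. The terms of such an expression have exponent $<c(A_i)\le\omega^{c(A_i)}$, and the inverse of such an expression is a term of exponent $<\omega^{c(A_i)}$. So, each coefficient of $A_i^{-1}$ is a finite sum of terms of exponent $<\omega^{c(A_i)}$. A homogeneous $A_i$ contributes a single factor of exponent $\omega^{c(A_i)}$. Hence, each coefficient of $T$ is a finite sum of terms of exponent $<e(T)$, and such a sum has complexity $<\omega^{e(T)}=c(T)$.

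For a sum of terms, (1) is now clear. If the sum is not homogeneous, then either one of its terms is not homogeneous, or each power of $t$ is missed by one of its terms. In both cases (2) follows.

Given a sequence as in the lemma, we can therefore choose expressions $A^{(j)}$ over $G_j$ for the $a^{(j)}$, with nonincreasing complexities. From some $j_0$ on the complexity is constant, so that we are always in case (1). Then for each $j\ge j_0$ the set $S(A^{(j_0)})$ has the form $gS(A^{(j)})g'$. If $G_j$ is normal in $G$, it follows that $S(A^{(j_0)})$ lies in one coset of $G_j$. The $G_j$ which are normal in $G$ have trivial intersection, so $S(A^{(j_0)})$ is a single element. Hence, $a^{(j_0)}\in\ff G_{j_0}$, a contradiction.
\end{proof}

\subsection{Flatness}

\begin{Theorem}\label{t:flat}
For every $\ff G$-module $V$ and every $i>0$,
\[
H_i(G;\,V\otimes\cD_G\otimes\cD_G)=0 .
\]
In particular, $H_i(G;\cD_G^{\otimes p})=0$ for all $p\ge2$ and $i>0$.
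\end{Theorem}

\begin{proof}
Let $P$ be the tensor product of $V$ with a free resolution of $\ff$ over $\ff G$. It is a complex of free $\ff G$-modules, exact in positive degrees. Put
\[
Z_j=(P\otimes\cD_j\otimes\cD_j)_{G_j},
\]
the complex of coinvariants. We must show that $H_i(Z_0)=0$. Since $P$ is free, any $G_j$-submodule of $\cD_j\otimes\cD_j$ determines a subcomplex of $Z_j$.

Given a finite set $S\subset\cD_j$, say that a chain in $Z_j$ is \emph{carried by $S$} if it is a sum of elements $x\otimes ha\otimes h'b$, with $a,b\in S$ and $h,h'\in G_j$. If $S\subset\ff G_j$, then every $i$-cycle carried by $S$ bounds, because the subcomplex $(P\otimes\ff G_j\otimes\ff G_j)_{G_j}\cong P\otimes\ff G_j$ is exact in positive degrees.

Fix $j$, and put $t=t_j$ and $R=\cD_{j+1}[t^{\pm1}]$. There is an isomorphism of complexes $(P\otimes R\otimes R)_{G_j}\cong Z_{j+1}[u^{\pm1}]$, where $u$ is an indeterminate, given by
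\begin{equation}\label{e:psi}
x\otimes at^\alpha\otimes bt^\beta\ \longmapsto\ \big(t^{-\beta}x\otimes t^{-\beta}at^\beta\otimes t^{-\beta}bt^\beta\big)\,u^{\alpha-\beta}
\end{equation}
for $a,b\in\cD_{j+1}$. Now expand the first factor $\cD_j$ in ascending powers of $t$ and the second one in descending powers. Then $\alpha-\beta$ is bounded below and takes each value only finitely often. So, \eqref{e:psi} defines a chain map
\[
\psi:Z_j\to Z_{j+1}((u)).
\]
The ring $R\otimes R$ acts on the right on $Z_j$ and on $Z_{j+1}[u^{\pm1}]$ by chain maps. Each of its elements shifts the powers of $u$ by bounded amounts. So, the action extends to $Z_{j+1}((u))$, and $\psi$ commutes with it.

We claim that $\psi$ is injective on homology. Let $z$ be a cycle such that $\psi(z)$ bounds. By the Ore condition there are nonzero $q,q'\in R$ such that $z'=z(q\otimes q')$ lies in the subcomplex $Z_{j+1}[u^{\pm1}]$. Then $\psi(z')$ bounds. The map $H_i(Z_{j+1})[u^{\pm1}]\to H_i(Z_{j+1})((u))$ is injective, so $z'$ bounds. Since $q\otimes q'$ acts invertibly on $Z_j$, the cycle $z$ bounds. This proves the claim.

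So, if $z$ is an $i$-cycle in $Z_j$ which does not bound, then some coefficient of $\psi(z)$ is an $i$-cycle in $Z_{j+1}$ which does not bound. If $z$ is carried by $S$, then by \eqref{e:psi} this coefficient is carried by a finite set of successors of elements of $S$.

Suppose $H_i(Z_0)\ne0$. We get finite sets $S_j\subset\cD_j$, none of which is contained in $\ff G_j$, such that each element of $S_{j+1}$ is a successor of an element of $S_j$. This is impossible if the series ends with the trivial group. Otherwise, K\"onig's Lemma produces a sequence which contradicts Lemma~\ref{l:descent}.
\end{proof}

\section{Obstructions}\label{s:obs}

\subsection{Powers with local coefficients}

In this section $\ff=\ff_p$ and $\pi=\zz/p$. Let $\cR$ be the standard free resolution of $\ff_p$ over $\ff_p\pi$, with one generator $e_a$ in each degree $a\ge0$.

Suppose $Y$ is a connected manifold with fundamental group $G$, that $Y'$ is a subspace, and that $V$ is an $\ff_pG$-module. Let $C_*$ be the singular chain complex, over $\ff_p$, of the universal cover of $Y$ relative to the inverse image of $Y'$. The group $\pi$ permutes the factors of $V^{\otimes p}$ cyclically. Form the double complex
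\[
\cK^{b,a}(Y,Y')=\Hom_{G\times\pi}(\cR_a\otimes C_b,\,V^{\otimes p})\cong C^b(Y,Y';V^{\otimes p}).
\]

By acyclic models there is a $\pi$-equivariant diagonal $\Delta:\cR\otimes C_*\to C_*^{\otimes p}$ which is natural, and hence $G$-equivariant. We can take $\Delta(e_a\otimes\sigma)$ to be a combination of tensor products of faces of $\sigma$. For a $b$-simplex $\sigma$ we then have
\begin{equation}\label{e:p0}
\Delta(e_{(p-1)b}\otimes\sigma)=\lambda_b\,\sigma^{\otimes p},\qquad\text{with }\lambda_b\in\ff_p^* .
\end{equation}
The nonvanishing of $\lambda_b$ is the fact that the zeroth Steenrod operation is the identity \cite[Ch.~VII, \S6]{se}. For a cocycle $y\in C^b(Y,Y';V)$, put
\[
P(y):=y^{\otimes p}\circ\Delta .
\]
This is a cocycle of total degree $pb$ in $\cK(Y,Y')$. Its formation commutes with shrinking $Y'$.

\begin{lemma}\label{l:power}
If a cocycle $x\in C^c(Y,Y';V)$ is not a coboundary, then neither is $P(x)$.
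\end{lemma}

\begin{proof}
If $c=0$, then $P(x)=x^{\otimes p}\ne0$. So, assume $c>0$. Filtering $\cK$ by $b$ gives a spectral sequence with
\[
E_2^{b,a}=H^b(Y,Y';H^a(\pi;V^{\otimes p})).
\]
If $\{v_i\}$ is a basis of $V$, then the $\pi$-module $V^{\otimes p}$ is the sum of a free module and the trivial module with basis $\{v_i^{\otimes p}\}$. Also, $(v+w)^{\otimes p}-v^{\otimes p}-w^{\otimes p}$ is a norm. So, for $a>0$, sending $v$ to the class of $e_a\mapsto v^{\otimes p}$ is an isomorphism of $G$-modules $V\to H^a(\pi;V^{\otimes p})$. Thus, $E_2^{b,a}=H^b(Y,Y';V)$ for $a>0$.

Let $y$ be a $b$-cocycle. Then $P(y)$ vanishes on $\cR\otimes C_{b'}$ for $b'<b$, and by \eqref{e:p0} its component in bidegree $(b,(p-1)b)$ is $\pm\lambda_b\,y^{\otimes p}$. Either $p=2$ or $(p-1)b$ is even. In both cases the product of a generator of $H^{(p-1)b}(\pi;\ff_p)$ with a generator in any degree is again a generator. Multiplying the classes $P(y)$ by elements of $H^*(\pi;\ff_p)$, we see that $E_2^{b,a}$ consists of permanent cycles whenever $a>0$ and $a\ge(p-1)b$.

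The class of $P(x)$ in $E_2^{c,(p-1)c}$ is $\pm\lambda_c[x]\neq0$. The differential $d_s$ which ends in this bidegree starts in bidegree $(c-s,\,(p-1)c+s-1)$. It vanishes by the previous paragraph. So, the class survives to $E_\infty$.
\end{proof}

\subsection{Lower bounds}\label{ss:lower}

\begin{proof}[Proof of Theorem A]
Suppose $G$ acts properly on a contractible $n$-manifold $X$. We may replace $X$ by its interior. After passing to a subgroup of finite index, we may assume that $G$ is residually poly-$\zz$ and preserves orientation. Then $G$ is torsion-free, and $Y=X/G$ is an oriented aspherical manifold. For every $G$-module $A$, Poincar\'e duality gives
\[
H^b_c(Y;A)=\varinjlim H^b(Y,Y-C;A)\cong H_{n-b}(G;A),
\]
where $C$ ranges over the compact subsets of $Y$.

Take $V=\cD_G$ and $c=n-k$. Since $H_k(G;V)\ne0$, there is a compactly supported $c$-cocycle $x$ which is not a coboundary in any $C^*(Y,Y-C;V)$ that contains it. By Lemma~\ref{l:power}, $P(x)$ represents a nonzero class of degree $pc$ in $\varinjlim\cK(Y,Y-C)$.

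Each row of this first quadrant double complex is a copy of $C^*_c(Y;V^{\otimes p})$. By duality and Theorem~\ref{t:flat}, the rows have no cohomology in degrees $<n$. So, neither does the total complex. Hence, $p(n-k)\ge n$, that is, $n\ge pk/(p-1)$.
\end{proof}

\begin{proof}[Proof of Theorem D(i)]
Pass to an orientable finite cover with residually poly-$\zz$ fundamental group. If $\bt_k\ne0$, then $\bt_{n-k}\neq0$ by (d) of Subsection~\ref{ss:betti}. By Theorem A, both $k$ and $n-k$ are at most $n-n/p$.
\end{proof}

\section{Thickenings}\label{s:thick}

In this section $G$ is any discrete group. By a \emph{$G$-spectrum} we mean a spectrum with a $G$-action, and a $G$-map is an equivalence if it is one on underlying spectra. Homology has integer coefficients and is reduced for based spaces.

\subsection{Desuspension}

\begin{Prop}\label{p:desusp}
Suppose $E$ is a $(b-1)$-connected $G$-spectrum, with $b\ge1$, such that $H_i(E)\otimes\zz[1/p]=0$ for $i<b'$. Let $d\le\min\{pb,2b'\}$. Then there is a simply connected, based $G$-space $\Phi$ and a $G$-map $\Sigma^\infty\Phi\to\Sigma E$ which is an isomorphism on $H_i$ for $i\le d$ and is onto for $i=d+1$.
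\end{Prop}

\begin{proof}
Put $Y=\Omega^\infty E$, a connected, based $G$-space. Let $Z$ be the homotopy fiber of the evaluation map $\epsilon:\Sigma^\infty Y\to E$. We use the Goodwillie--Arone tower for $\Sigma^\infty\Omega^\infty$ (see \cite{ak}). It gives a convergent tower for $Z$, natural in $E$, with layers
\[
D_jE=(E^{\wedge j})_{h\Sigma_j},\qquad j\ge2 .
\]
The layer $D_jE$ is $(jb-1)$-connected, and after inverting $p$ it is $(jb'-1)$-connected. So, for $i<d$ we have two facts. First, since $i<2b'$, every element of $H_i(Z)$ has $p$-power order. Second, since $i<pb$, the group $H_i(Z)$ has a finite natural filtration whose quotients are subquotients of the groups $H_i(D_jE)$ with $2\le j<p$.

For an integer $a$, let $[a]:E\to E$ be multiplication by $a$. It is a $G$-map, and it induces self-maps of $Y$ and of $Z$. For $j<p$, the group $H_i(D_jE)\otimes\zz_{(p)}$ is a quotient of $H_i(E^{\wedge j})\otimes\zz_{(p)}$, so $[a]$ acts on it as multiplication by $a^j$. Choose integers $n_1,\dots,n_{p-1}$ such that
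\[
\sum_a n_a\,a=1,\qquad\text{and}\qquad \sum_an_a\,a^j\equiv0 \pmod p\quad\text{for }2\le j\le p-1 .
\]
To do this, solve the Vandermonde system mod $p$ and then alter $n_1$ by a multiple of $p$. The operator $\sum n_a[a]_*$ acts on the exact homology sequence of $Z\to\Sigma^\infty Y\to E$. It is the identity on $H_*(E)$. For $i<d$ it acts on each filtration quotient of $H_i(Z)$ as a multiple of $p$, so it is locally nilpotent on $H_i(Z)$.

Using the suspension coordinate to add maps, define a $G$-map
\[
\theta=\sum_a n_a\,\Sigma\Omega^\infty[a]:\Sigma Y\to\Sigma Y .
\]
Let $\Phi$ be its mapping telescope. Since $\sum n_aa=1$, the $G$-maps $\Sigma\epsilon\circ\Sigma^\infty\theta$ and $\Sigma\epsilon$ are homotopic. So, $\Sigma\epsilon$ extends to a $G$-map $\Sigma^\infty\Phi\to\Sigma E$. Take the direct limit of the exact sequence under $\sum n_a[a]_*$. The terms $H_i(Z)$ with $i<d$ become $0$, while $H_i(Y)$ becomes $H_{i+1}(\Phi)$. The proposition follows.
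\end{proof}

\subsection{Construction of the thickening}

Now suppose $G$, $k$, $r$ and $n$ are as in Theorem B. Let $K$ be a finite $k$-dimensional simplicial model for $BG$, and let $B$ be a smooth regular neighborhood of $K$ in some $\rr^N$. Let $Q$ be the universal cover of $B$ with its boundary collapsed to a point. It is a based $G$-complex, free away from the basepoint. Put
\[
E=\Sigma^{n-2-N}\Sigma^\infty Q .
\]
By Poincar\'e duality, the chain complex of $E$ is equivalent to $C^{n-2-*}(K;\zz G)$. This is a finite free $\zz G$-complex, concentrated in degrees $n-2-k$ through $n-2$. So, we may take
\[
b=n-2-k,\qquad b'=n-2-r,\qquad d=n-2
\]
in Proposition~\ref{p:desusp}. Indeed, the inequality $n\ge pk/(p-1)+2$ says that $pb\ge d$, which also gives $b\ge1$, and the inequality $n\ge2r+2$ says that $2b'\ge d$. Let $\Phi$ be the resulting $G$-space.

\begin{lemma}\label{l:finite}
There is a simply connected, based $G$-complex $\Psi$, obtained from a point by attaching finitely many free orbits of cells, such that $\Sigma^\infty\Psi$ is $G$-equivalent to $\Sigma E$.
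\end{lemma}

\begin{proof}
We use Wall's argument \cite{wall1}. We build complexes $\Psi_j$ of dimension $\le j$, with cells of dimension $\ge2$, and $G$-maps $\Psi_j\to\Phi$ such that $H_i(\Sigma E,\Psi_j)=0$ for $i\le j$. Start with $\Psi_1$ a point.

Suppose $\Psi_j$ has been constructed and $j\le n-2$. By Proposition~\ref{p:desusp}, $H_i(\Phi,\Psi_j)\to H_i(\Sigma E,\Psi_j)$ is an isomorphism for $i\le j$ and is onto for $i=j+1$. By the Hurewicz Theorem, $\pi_{j+1}(\Phi,\Psi_j)\cong H_{j+1}(\Phi,\Psi_j)$. The module $H_{j+1}(\Sigma E,\Psi_j)$ is finitely generated, since it is the first homology group of a finite free complex which can be nonzero. Lift generators to $\pi_{j+1}(\Phi,\Psi_j)$ and attach one free orbit of $(j+1)$-cells for each. This gives $\Psi_{j+1}$.

At the last step, when $j=n-2$, the relative chain complex is equivalent to a finite free complex of dimension $\le n-1$, and its only homology is in degree $n-1$. That module is therefore stably free. Make it free by wedging $\Psi_{n-2}$ with finitely many free orbits of $(n-2)$-spheres, and use a basis as the set of generators. Then $\Psi=\Psi_{n-1}$ satisfies $H_*(\Sigma E,\Psi)=0$.
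\end{proof}

\begin{proof}[Proof of Theorem B]
Put $\partial=\widetilde K\times_G\Psi$, and let $X$ be the mapping cylinder of the projection $\partial\to K$. Then $(X,\partial)$ is homotopy equivalent to a finite pair, and $\pi_1(\partial)\to\pi_1(X)=G$ is an isomorphism. The quotient $\widetilde X/\widetilde\partial$ of the universal covers is $G$-equivalent to $\Sigma\Psi$. So, there is a $G$-equivalence
\begin{equation}\label{e:thom}
\Sigma^\infty(\widetilde X/\widetilde\partial)\simeq\Sigma^2E=\Sigma^{n-N}\Sigma^\infty Q .
\end{equation}
Passing to homotopy orbits, we get $\Sigma^\infty(X/\partial)\simeq\Sigma^{n-N}\Sigma^\infty(B/\partial B)$. The collapse map $S^N\to B/\partial B$ thus gives a stable map $\kappa:S^n\to X/\partial$. Let $[X]\in H_n(X,\partial)$ be its Hurewicz image.

We claim that $(X,\partial)$ is a Poincar\'e pair with fundamental class $[X]$. Put $C=C_*(\widetilde X,\widetilde\partial)$. Cap products $H^j(X;A)\otimes H_n(X,\partial)\to H_{n-j}(X,\partial;A)$ are induced by the diagonal $C\to C_*(\widetilde X)\otimes C$. Since $\widetilde X$ is contractible, the diagonal is a $G$-homotopy inverse to the map given by the augmentation. So, these cap products depend only on the $G$-homotopy type of $C$. The same is true for $(B,\partial B)$. By \eqref{e:thom}, cap product with $[X]$ is then identified with cap product with the fundamental class of $B$, and so it is an isomorphism for every $G$-module $A$. Since the pair is finite, the isomorphism $H^j(X,\partial;A)\cong H_{n-j}(X;A)$ follows by dualizing, and duality for $\partial$ follows from the Five Lemma. This proves the claim.

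Applying transversality to $\kappa$ gives a degree one normal map from a framed $n$-manifold with boundary to $(X,\partial)$. Since $n\ge6$ and $\pi_1(\partial)\cong\pi_1(X)$, Wall's $\pi$-$\pi$ Theorem \cite[Theorem 3.3]{wall2}, in its version for homotopy equivalences, shows that this map is normally bordant to a homotopy equivalence of pairs. So, $K\simeq X$ is homotopy equivalent to a compact smooth $n$-manifold with boundary.
\end{proof}

\section{Examples}\label{s:ex}

For a flag complex $L$, let $W_L$ and $A_L$ denote the right-angled Coxeter and Artin groups. A \emph{coloring} of $L$ is a map from its vertex set to a set $V$ which sends adjacent vertices to distinct elements. It induces a homomorphism $W_L\to(\zz/2)^V$. The following lemma is well known.

\begin{lemma}\label{l:color}
If $L$ is finite, the kernel of $W_L\to(\zz/2)^V$ is special and residually torsion-free nilpotent.
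\end{lemma}

\begin{proof}
The kernel acts freely on the Davis complex of $W_L$. The quotient is a nonpositively curved cube complex whose vertices are elements of $(\zz/2)^V$ and whose edges are labeled by vertices of $L$. Orient an edge labeled $v$ in the direction in which the coordinate given by the color of $v$ goes from $0$ to $1$. Opposite edges of a square are oriented in the same way, because adjacent vertices have distinct colors. The labels and orientations define a local isometry to the Salvetti complex of $A_L$. So, the kernel embeds in $A_L$, which is residually torsion-free nilpotent \cite{dk}.
\end{proof}

\subsection{Graph products}\label{ss:gp}

\begin{example}\label{ex:seed}(\emph{The groups $H_p$}).
Let $p$ be an odd prime and let $L$ be a flag triangulation of $S^1\cup_pD^2$, with vertex set $V$. Let $\Gamma$ be the graph product over $L$ of groups $G_v=(\zz/2)^s$, of order $q=2^s$. Define $H_p$ to be the kernel of $\Gamma\to\prod_vG_v$. Since $\Gamma$ is a right-angled Coxeter group with commutator subgroup $H_p$, Lemma~\ref{l:color} applies to $H_p$. We fix $q$ large enough for the next lemma to hold.

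The group $\Gamma$ acts on a contractible $3$-complex $X$, the development of the graph product complex, which is a right-angled building (cf.\ \cite[\S1.2]{dls}). A strict fundamental domain is the cone $F$ on the barycentric subdivision $L'$ of $L$. The stabilizer of a simplex $\sigma_0<\cdots<\sigma_j$ of $L'$ is the product of the $G_v$ over the vertices of $\sigma_0$. Points of $F-L'$ have trivial stabilizer. The subgroup $H_p$ acts freely, so $X/H_p$ is a finite $3$-dimensional model for $BH_p$.
\end{example}

\begin{lemma}\label{l:seed}
Put $H=H_p$. Then $H^3(H;\zz H)$ is annihilated by $p$. If $q$ is sufficiently large, then $\bt_3(H;\ff_p)\ne0$ and $\bt_2(H;\ff_2)\ne0$.
\end{lemma}

\begin{proof}
Let $X^s$ be the union of the translates of $L'$. It is $2$-dimensional, so $H^3(H;\zz H)=H^3_c(X)$ is a quotient of
\[
H^3_c(X,X^s)=\bigoplus_\Gamma H^3(F,L')=\bigoplus_\Gamma\zz/p .
\]

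Put $I=[\Gamma:H]$, and let $f$ be the number of triangles in $L'$. Take $\ff=\ff_p$ and $\cD=\cD_H$, and consider the exact sequence
\[
H_3(X/H;\cD)\to H_3(X/H,X^s/H;\cD)\to H_2(X^s/H;\cD).
\]
The middle term has dimension $I\cdot\dim H_2(L;\ff_p)=I$. The stabilizer of a triangle of $L'$ has order $q$, so $X^s/H$ has $If/q$ triangles. Hence, $\bt_3(H;\ff_p)\ge I(1-f/q)$, which is positive for $q>f$.

The complex $X/H$ is the polyhedral product over $L$ of the pairs $(\operatorname{Cone}G_v,G_v)$. So,
\[
\chi(H)/I=\sum_\sigma(q^{-1}-1)^{|\sigma|},
\]
where $\sigma$ ranges over the simplices of $L$, including the empty one, and $|\sigma|$ is the number of vertices. This is a polynomial in $q^{-1}$. Its constant term is $1-\chi(L)=0$, and its linear coefficient is $\sum_v(1-\chi(\Lk v))$. The latter is positive, since each link is a connected graph which contains a cycle. Thus, $\chi(H)>0$ for large $q$. Since $\bt_0=0$ and $X$ is $3$-dimensional, $\bt_2(H;\ff_2)\ge\chi(H)>0$.
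\end{proof}

\begin{proof}[Proof of Theorem C]
By Lemma~\ref{l:seed} and (c) of Subsection~\ref{ss:betti}, the numbers $\bt_{3m}(G;\ff_p)$ and $\bt_{2m}(G;\ff_2)$ are nonzero. The lower bound in (i) is Theorem A at the prime $3$, and the lower bound in (ii) is Theorem A at the prime $2$.

The complex $C_c^*(X;\zz[1/p])$ has cohomology only in degrees $\le2$. By the K\"unneth Formula, $H^j(G;\zz G)\otimes\zz[1/p]=0$ for $j>2m$. So, Theorem B applies with $k=3m$ and $r=2m$. If $p=3$, we can take $n=\lceil9m/2\rceil+2$. If $p\ge5$, then $3p/(p-1)<4$, and we can take $n=4m+2$.
\end{proof}

\subsection{Closed manifolds}\label{ss:closed}

We recall the reflection group trick \cite[\S11.1]{davis}. Suppose $B$ is a compact aspherical PL manifold with nonempty boundary and $G=\pi_1B$. Let $L$ be a flag PL triangulation of $\partial B$, with vertex set $V=\{v_1,\dots,v_l\}$. The mirrors of $B$ are the dual cells $B_v$. Reflecting in all of them gives a closed aspherical PL manifold
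\[
M=\cU((\zz/2)^V,B).
\]
Let $\widetilde L$ be the inverse image of $L$ in the universal cover $\widetilde B$. The universal cover of $M$ is $\cU(W_{\widetilde L},\widetilde B)$, and $\pi_1M=C\rtimes G$, where $C$ is the kernel of the homomorphism $W_{\widetilde L}\to(\zz/2)^V$ given by the coloring $\widetilde L\to L$.

\begin{lemma}\label{l:residual}
If $G$ is residually poly-$\zz$, then so is $\pi_1M$.
\end{lemma}

\begin{proof}
It suffices to find a poly-$\zz$ quotient in which a given nontrivial element $\gamma\in C$ survives. The element $\gamma$ is a word in a finite set $T$ of vertices of $\widetilde L$. Only finitely many $g\neq1$ in $G$ move a vertex of $T$ to a vertex equal or adjacent to a vertex of $T$. Poly-$\zz$ groups are residually finite. So, there is a poly-$\zz$ quotient $\bar G$ of $G$, and a finite quotient of $\bar G$ whose kernel $G'\le G$ contains none of these elements.

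The complex $L''=\widetilde L/G'$ is a finite flag complex on which $\bar G$ acts. The subcomplex spanned by $T$ maps isomorphically onto a full subcomplex of $L''$. Hence, the image of $\gamma$ in $C''=\ker(W_{L''}\to(\zz/2)^V)$ is nontrivial. By Lemma~\ref{l:color}, it survives in $C''/N$ for some term $N$ of the rational lower central series of $C''$. The subgroup $N$ is characteristic, and $C''/N$ is a finitely generated torsion-free nilpotent group. So, $(C''/N)\rtimes\bar G$ is a poly-$\zz$ quotient of $\pi_1M$ in which $\gamma$ survives.
\end{proof}

The next proposition is proved by cutting along walls, as in \cite{os}.

\begin{Prop}\label{p:closed}
Suppose $B$ is a compact aspherical PL $n$-manifold with residually poly-$\zz$ fundamental group and $\bt_k(B;\ff)\ne0$. Then there is a closed aspherical manifold of dimension $\le n$ with residually poly-$\zz$ fundamental group and $\bt_k(\,\cdot\,;\ff)\neq0$.
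\end{Prop}

\begin{proof}
The proof is by induction on $n$. We may assume $\partial B\ne\emptyset$. Let $M_i\subset M$ be the result of reflecting $B$ in the mirrors indexed by $v_1,\dots,v_i$, so that $M_0=B$ and $M_l=M$. Then $M_i$ is the double of $M_{i-1}$ along $N_i$, the union of the copies of $B_{v_i}$ in $M_{i-1}$. This union is a compact PL $(n-1)$-manifold.

Each component of the inverse image of $M_i$, or of $N_i$, in the universal cover of $M$ has the form $\cU(W',\widetilde B)$, respectively $\cU(W',\widetilde B_v)$, for a special subgroup $W'$ of $W_{\widetilde L}$. Here $\widetilde B_v$ is a mirror of $\widetilde B$. These spaces are contractible by \cite[Theorem 9.1.4]{davis}. So, $M_i$ and the components of $N_i$ are aspherical and $\pi_1$-injective in $M$. By Lemma~\ref{l:residual}, their fundamental groups are residually poly-$\zz$.

If a component of some $N_i$ has $\bt_k\neq0$, apply the inductive hypothesis to it. Otherwise, put $\cD=\cD_{\pi_1M}$. By (b) of Subsection~\ref{ss:betti}, $H_k(N_i;\cD)=0$ for all $i$, while $H_k(B;\cD)\ne0$. The Mayer--Vietoris sequence shows that each map $H_k(M_{i-1};\cD)\to H_k(M_i;\cD)$ is injective. Hence, $\bt_k(M;\ff)\neq0$.
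\end{proof}

\begin{proof}[Proof of Theorem D(ii)]
Apply Proposition~\ref{p:closed}, with $\ff=\ff_p$ and $k=3m$, to the thickening of $B(H_p)^m$ constructed in the proof of Theorem C.
\end{proof}

By \eqref{e:growth}, every $d$-sheeted cover of one of these manifolds has mod $p$ Betti number at least $d$ in degree $3m$.

\section{Questions}\label{s:q}

We end with three questions which our methods leave open.

\begin{Question}
Is $\rho_p=1-1/p$ for $p\ge5$?
\end{Question}

By Theorem B and Proposition~\ref{p:closed}, it would be enough to find one residually poly-$\zz$ group $G$, with a finite $k$-dimensional classifying space ($k\geq1$) and $\bt_k(G;\ff_p)\ne0$, whose cohomological dimension over $\zz[1/p]$ is at most $pk/(2p-2)$. One would then take its powers. For $H_p$ the ratio of the two dimensions is $2/3$, which is small enough only when $p=3$.

\begin{Question}
Does Theorem D(i) hold for all residually finite fundamental groups, if $\bt_k(M;\ff_p)$ is replaced by the infimum in \eqref{e:growth}?
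\end{Question}

\begin{Question}
Theorem D(i) allows a closed aspherical $5$-manifold to have mod $p$ homology growth in degrees $2$ and $3$ when $p$ is odd. Does this occur?
\end{Question}

\end{document}
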